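\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\numberwithin{equation}{section} \numberwithin{thm}{section}
\numberwithin{lem}{section} \numberwithin{prop}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bfa}{{\boldsymbol \alpha}}
\newcommand{\bfb}{{\boldsymbol \beta}}
\newcommand{\bfx}{{\boldsymbol \xi}}
\newcommand{\bfe}{{\mathbf e}}
\newcommand{\bfh}{{\mathbf h}}
\newcommand{\bfm}{{\mathbf m}}
\newcommand{\bfy}{{\mathbf y}}
\newcommand{\bfz}{{\mathbf z}}

\begin{document}
\title[Diagonal ellipsoids with algebraic coefficients]{Lattice points in diagonal ellipsoids with algebraic coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11P21; Secondary 11J13, 11J87}
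\keywords{Lattice points in ellipsoids, theta series, subspace theorem, simultaneous approximation}

\begin{abstract}
We determine, up to an absolute constant factor, the power saved in the lattice point problem for every diagonal ellipsoid with algebraic coefficients. The saving is comparable with the dimension of the rational span of the coefficients. The proof rests on a theorem about simultaneous approximation by fractions with distinct denominators.
\end{abstract}
\maketitle

\section{Introduction}

The counting of lattice points in ellipsoids of high dimension begins with the work of Landau, Walfisz and Jarn\'ik (see the survey \cite{IKKN}). For $d\geq 2$ and positive numbers $\alpha_{1},\ldots,\alpha_{d}$, put
$$Q(\bfm)=\alpha_{1}m_{1}^{2}+\cdots+\alpha_{d}m_{d}^{2}$$
and
$$P_{Q}(R)=\#\{\bfm\in\Z^{d}:\ Q(\bfm)\leq R^{2}\}-\operatorname{vol}\{\bfy\in\R^{d}:\ Q(\bfy)\leq R^{2}\}.$$
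Let $\omega(Q)$ be the infimum of the exponents $w$ for which $P_{Q}(R)\ll R^{w}$ as $R\to\infty$. We call $d-\omega(Q)$ the \emph{saving}. Landau showed that
$$(d-1)/2\leq \omega(Q)\leq d-2+2/(d+1),$$
and the saving is exactly $2$ when $d\geq 5$ and the coefficients are commensurable. Jarn\'ik \cite{Jar} found in 1928 that a typical form behaves very differently: if $d\geq 5$, then $\omega(Q)\leq d/2$ for almost all $(\alpha_{1},\ldots,\alpha_{d})$.

Far less is known about a given form. Bentkus and G\"otze \cite{BG} for $d\geq 9$, and then G\"otze \cite{Got} for $d\geq 5$, proved the bound $o(R^{d-2})$ for all irrational ellipsoids, diagonal or not. Buterus, G\"otze, Hille and Margulis \cite{BGHM} gain a further small power of $R$ under a diophantine condition. Large savings were obtained by Divi\v{s} \cite{Div}, following Jarn\'ik, for forms in which every coefficient is repeated many times. Suppose that the distinct coefficients are $r$ algebraic numbers linearly independent over $\Q$, and that each occurs at least $2r$ times. His theorem, together with that of Schmidt \cite{Sch} on simultaneous approximation, then gives $\omega(Q)=d-2r$. The hypothesis forces $d\geq 2r^{2}$, so this saving is at most $\sqrt{2d}$. We know of no earlier estimate for a diagonal form with algebraic coefficients that saves more than a constant multiple of $\sqrt{d}$.

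Two questions are thus left open. The first is whether any such form has a saving proportional to $d$, as almost all real forms do. The second is what governs the saving when the coefficients are not repeated. Our main result answers both.

\begin{thm}\label{thmA}
Let $\alpha_{1},\ldots,\alpha_{d}$ be positive algebraic numbers which span a vector space of dimension $r$ over $\Q$. Then
$$d-2r\leq \omega(Q)\leq d-\frac{r}{90}.$$
\end{thm}

The saving therefore has order $r$ for every diagonal form with algebraic coefficients. The lower bound for $\omega(Q)$ is a classical pigeonhole argument, and the forms of Divi\v{s} attain it. The content of the theorem is the upper bound, which permits arbitrary non-linear relations among the coefficients. It applies with $r=d$, for instance, to every basis of a real number field consisting of positive numbers. As $P_{Q}$ is the remainder in Weyl's law on a product of $d$ circles, the theorem also determines the order of the saving in that law for every rectangular torus with algebraic side lengths.

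We have not tried to optimise the constant $90$. When the coefficients satisfy no relation of low degree, one can come much closer to the exponent of Jarn\'ik.

\begin{thm}\label{thmB}
Let $\alpha_{1},\ldots,\alpha_{d}$ be positive algebraic numbers, and suppose that the products $\alpha_{1}^{e_{1}}\cdots\alpha_{d}^{e_{d}}$ with $0\leq e_{j}\leq\delta$ are linearly independent over $\Q$. Then
$$\omega(Q)\leq 0.643\,d+2\ \ \text{if $\delta=1$},\qquad\qquad \omega(Q)\leq \tfrac{3}{5}\,d+2\ \ \text{if $\delta=7$}.$$
\end{thm}

By a theorem of Besicovitch \cite{Bes}, these two cases include $\alpha_{j}=p_{j}^{1/2}$ and $\alpha_{j}=p_{j}^{1/8}$ respectively, where $p_{1},\ldots,p_{d}$ are distinct primes. Neither theorem gives the exact value of $\omega(Q)$. In particular, we do not prove that these forms satisfy $\omega(Q)\leq d/2$.

As in the work of Jarn\'ik, the remainder is controlled by an integral in $t$ of a product of $d$ theta series. The $j$th factor is large only if $\alpha_{j}t$ is close to a fraction with a small denominator $q_{j}$. To save a power of order $r$, one must show that most of the $q_{j}$ exceed a fixed power of $R$, and this must be done for $t$ as large as $R^{cr}$. The parameter $t$ is real and arbitrary, and the denominators are unrelated to one another. The following theorem supplies what is needed.

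\begin{thm}\label{thmC}
Let $N\geq 7$, and let $\alpha_{1},\ldots,\alpha_{N}$ be real algebraic numbers linearly independent over $\Q$. If the real number $t$ is sufficiently large, then there are no integers $a_{j},q_{j}$ such that
\begin{equation}\label{system}
1\leq q_{j}\leq t^{1/(8N)},\qquad \Big\lvert \alpha_{j}t-\frac{a_{j}}{q_{j}}\Big\rvert\leq t^{-3/N}\qquad (1\leq j\leq N).
\end{equation}
\end{thm}

The exponent $1/(8N)$ has the correct order, because the second inequality can always be satisfied with $q_{j}=\lceil t^{3/N}\rceil$. The obvious approach is to apply Schmidt's theorem with the common denominator $q_{1}\cdots q_{N}$. It yields an exponent of order $1/N^{2}$ in place of $1/(8N)$, and hence a saving of order $\sqrt{r}$ only.

We apply the subspace theorem instead to polynomials in the $a_{j}/q_{j}$ whose degree in each variable is restricted, and we sort them by their order of vanishing at an algebraic point. Filtrations of this kind are due to Faltings and W\"ustholz \cite{FW}, and were developed by Corvaja and Zannier \cite{CZ}, Evertse and Ferretti \cite{EF}, and McKinnon and Roth \cite{MR}. The difficulty is that the solutions of (\ref{system}) may lie on an unknown variety through that point, so the average order of vanishing has to be estimated on every such variety. Without the restriction on the degrees, one could do this by counting monomials, as in \cite{EF}, in coordinates dual to the Galois conjugates of the point. The restriction, however, does not survive a linear change of coordinates. We therefore bound the degrees by $p-1$ for a large prime $p$, and reduce modulo $p$. The ideal generated by the $p$th powers of the variables is then independent of the coordinates. This invariance is familiar from the study of Frobenius direct images (see Sun \cite{Sun}).

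The paper is arranged as follows. Section \ref{secprelim} records the subspace theorem and reduces the lattice point problem to one about theta series. The estimate for orders of vanishing is proved in Section \ref{secorders}, and Theorem \ref{thmC} is deduced from it in Section \ref{secsubspace}. Theorems \ref{thmA} and \ref{thmB} are proved in Sections \ref{secpoint} and \ref{secindep}.

We write $e(x)=e^{2\pi ix}$, and $\lVert x\rVert$ for the distance from $x$ to $\Z$. For a vector $\bfe$ of non-negative integers, we put $\lvert\bfe\rvert=\sum e_{j}$ and $\bfy^{\bfe}=\prod y_{j}^{e_{j}}$. The letter $\varepsilon$ denotes an arbitrarily small positive number, which may change from line to line, and $R$ is always large. Implied constants may depend on the $\alpha_{j}$, on $\varepsilon$ and on all other fixed parameters, but not on $R$ or $t$. Those which come from the subspace theorem are ineffective.

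\section{Preliminary reductions}\label{secprelim}

We use the subspace theorem in its original form, together with a standard corollary. Both are proved in \cite[Chapter VI]{Sch}.

\begin{thm}[Schmidt]\label{schmidt}
Let $\varepsilon>0$.

\noindent\textup{(i)} Let $\Lambda_{1},\ldots,\Lambda_{h}$ be linearly independent linear forms in $h\geq 2$ variables with complex algebraic coefficients. The non-zero $\bfz\in\Z^{h}$ with $\lvert\Lambda_{1}(\bfz)\cdots\Lambda_{h}(\bfz)\rvert<\lvert\bfz\rvert^{-\varepsilon}$ lie in finitely many proper subspaces of $\Q^{h}$.

\noindent\textup{(ii)} If $\alpha_{1},\ldots,\alpha_{n}$ are real algebraic numbers linearly independent over $\Q$, then $\lvert h_{1}\alpha_{1}+\cdots+h_{n}\alpha_{n}\rvert\gg\lvert\bfh\rvert^{1-n-\varepsilon}$ for all non-zero $\bfh\in\Z^{n}$.
\end{thm}

The first part will be applied to sequences, in the following way.

\begin{lem}\label{lemseq}
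Consider a sequence of pairs $(\bfz,H)$ with $\bfz\in\Z^{h}$, $H\to\infty$ and $\lvert\bfz\rvert\leq H^{O(1)}$. Suppose that each proper subspace of $\Q^{h}$ contains $\bfz$ for only finitely many terms. If $\Lambda_{1},\ldots,\Lambda_{h}$ are linearly independent linear forms with algebraic coefficients, and
$$\Lambda_{1}(\bfz)\cdots\Lambda_{h}(\bfz)\ll H^{\gamma}$$
along the sequence, then $\gamma\geq 0$.
\end{lem}

\begin{proof}
All but finitely many of the $\bfz$ are non-zero, and this settles the case $h=1$. If $h\geq 2$ and $\gamma<0$, then all but finitely many terms satisfy the inequality in Theorem \ref{schmidt}(i) for some fixed $\varepsilon>0$. Infinitely many then lie in one proper subspace, contrary to the hypothesis.
\end{proof}

We next introduce the theta series. For real $t$, put $s=R^{-2}+2\pi it$ and
$$\vartheta_{j}(t)=\sum_{m\in\Z}e^{-\alpha_{j}sm^{2}},\qquad \Theta(t)=\vartheta_{1}(t)\cdots\vartheta_{d}(t).$$
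Let $q_{j}$ be the least positive integer with $\lVert q_{j}\alpha_{j}t\rVert\leq 1/R$, and let $a_{j}$ be the integer nearest to $q_{j}\alpha_{j}t$. Then $(a_{j},q_{j})=1$, and $q_{j}\leq R$ by Dirichlet's theorem. We define
\begin{equation}\label{rho}
\rho_{j}=\rho_{j}(t)=\max\big(q_{j},\,R^{2}\lvert q_{j}\alpha_{j}t-a_{j}\rvert\big),
\end{equation}
so that $1\leq\rho_{j}\leq R$. The next two lemmas are classical, and we include the short proofs.

\begin{lem}\label{lemtheta}
One has $\vartheta_{j}(t)\ll R\rho_{j}^{-1/2}$.
\end{lem}

\begin{proof}
We drop the index $j$ and put $z=\alpha s-2\pi ia/q$. Poisson summation in residue classes modulo $q$ gives
\begin{equation}\label{poisson}
\vartheta(t)=\frac{1}{q}\Big(\frac{\pi}{z}\Big)^{1/2}\sum_{l\in\Z}\exp\Big(-\frac{\pi^{2}l^{2}}{q^{2}z}\Big)\sum_{b=1}^{q}e\Big(\frac{lb-ab^{2}}{q}\Big).
\end{equation}
The Gauss sums have modulus at most $\sqrt{2q}$. Also $q\lvert z\rvert\asymp\rho R^{-2}\leq 1/R$, so the real part of $1/(q^{2}z)$ is $\alpha R^{-2}(q\lvert z\rvert)^{-2}\gg 1$. It follows that $\vartheta(t)\ll(q\lvert z\rvert)^{-1/2}\ll R\rho^{-1/2}$.
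\end{proof}

\begin{lem}\label{lemred}
For each fixed $K\geq 1$ one has
$$P_{Q}(R)\ll R^{d-1-K}+R^{d/2}+\int_{1/R}^{R^{K}}\lvert\Theta(t)\rvert\frac{dt}{t}.$$
\end{lem}

\begin{proof}
Let $A(y)$ be the number of lattice points with $Q\leq y$, and let $V(y)$ be the volume of that region. The Laplace transforms of $A$ and $V$ at the point $s$ are $\Theta(t)/s$ and $\Theta_{0}(t)/s$, where $\Theta_{0}(t)=\prod_{j}(\pi/(\alpha_{j}s))^{1/2}$. Fix a smooth function $\phi\geq 0$ with support in $[-1,1]$ and integral $1$. Put $\Delta=R^{1-K}$, let
$$A^{*}(Y)=\int A(Y-\Delta y)\phi(y)\,dy,$$
and define $V^{*}$ in the same way. Since $A$ is non-decreasing, $A(R^{2})$ lies between the two numbers $A^{*}(R^{2}\pm\Delta)$. Moreover $V^{*}(R^{2}\pm\Delta)=V(R^{2})+O(R^{d-1-K})$. It therefore suffices to bound $A^{*}(Y)-V^{*}(Y)$ for $Y=R^{2}\pm\Delta$.

Write $\Phi(w)=\int\phi(y)e^{-wy}\,dy$. Laplace inversion gives
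$$A^{*}(Y)-V^{*}(Y)=\int_{-\infty}^{\infty}\big(\Theta(t)-\Theta_{0}(t)\big)\Phi(\Delta s)e^{sY}\frac{dt}{s}.$$
Here $e^{sY}\ll 1$, and $\Phi(\Delta s)\ll(1+\Delta\lvert t\rvert)^{-d}$. When $\lvert t\rvert\leq 1/R$, the identity (\ref{poisson}) with $a=0$ and $q=1$ shows that, for some $c>0$,
$$\Theta(t)-\Theta_{0}(t)\ll\lvert s\rvert^{-d/2}\exp\big(-c(R\lvert s\rvert)^{-2}\big)\ll R^{d/2+1}\lvert s\rvert.$$
This range contributes $O(R^{d/2})$, as does the term $\Theta_{0}$ on $\lvert t\rvert>1/R$. Since $\Theta(t)\ll R^{d}$, the term $\Theta$ contributes $O(1)$ on $\lvert t\rvert>R^{K}$. What remains is bounded by the stated integral, because $\lvert\Theta(-t)\rvert=\lvert\Theta(t)\rvert$.
\end{proof}

\section{Orders of vanishing at an algebraic point}\label{secorders}

This section is purely algebraic. Let $N=n+1$, and let $\bfb=(\beta_{1},\ldots,\beta_{n})$ be a vector of algebraic numbers such that $1,\beta_{1},\ldots,\beta_{n}$ are linearly independent over $\Q$. Fix a finite Galois extension $k\subset\mathbb{C}$ of $\Q$ containing the $\beta_{j}$. The numbers $1,\beta_{1},\ldots,\beta_{n}$ extend to a basis of $k$, and the matrix formed by the conjugates of a basis is invertible. Hence there are automorphisms $\sigma_{0},\ldots,\sigma_{n}$ of $k$ for which the vectors
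$$\mathbf{v}_{i}=(1,\sigma_{i}\beta_{1},\ldots,\sigma_{i}\beta_{n})\qquad(0\leq i\leq n)$$
are linearly independent. We call a prime $p$ \emph{good} if, at some prime ideal $\mathfrak{p}$ of $k$ above $p$, these vectors are integral and their determinant is a unit. Every large prime is good. We fix a good prime $p$.

Let $U$ be the space of polynomials in $\Q[y_{1},\ldots,y_{n}]$ of degree at most $p-1$ in each variable. Let $U_{D}$ consist of those of total degree at most $D$, with $U_{D}=0$ for $D<0$. Given any subspace $I$ of $U$, we write
$$A_{D}=(U_{D}+I)/I,\qquad u(D)=\dim A_{D}.$$
The polynomials $(\bfy-\bfb)^{\bfe}$ with $0\leq e_{j}\leq p-1$ and $\lvert\bfe\rvert\leq D$ form a basis of $U_{D}\otimes k$. For $0\leq\nu\leq D$, let $F_{D}^{\nu}(\bfb)$ be the span of those with $\lvert\bfe\rvert\geq\nu$, and let $c_{D}(\nu)$ be the codimension of its image in $A_{D}\otimes k$. The space $U_{\nu-1}\otimes k$ is a complement of $F_{D}^{\nu}(\bfb)$, whence
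\begin{equation}\label{easy}
c_{D}(\nu)\leq u(\nu-1).
\end{equation}
This bound is weak when $u$ grows slowly and $\nu$ is close to $D$. The following proposition improves it in that range, uniformly in $I$.

\begin{prop}\label{propfrob}
For every $D\geq 1$ one has
$$\sum_{\nu=1}^{D}c_{D}(\nu)\leq\frac{D}{N}\,u(D)+(p-1)u(D-p)+\sum_{l\geq p}u(D-l).$$
\end{prop}

\begin{proof}
By (\ref{easy}), the terms with $\nu\leq D-p+1$ contribute at most the last sum. The other terms have $\nu=D-b$ with $0\leq b\leq\min(p-2,D-1)$. Put
$$J=(I\cap U_{D})+U_{D-p},$$
and for these $b$ let $c'(b)$ be the codimension of $J\otimes k+F_{D}^{D-b}(\bfb)$ in $U_{D}\otimes k$. Then $c_{D}(D-b)\leq c'(b)+u(D-p)$, so it is enough to prove that
\begin{equation}\label{goal}
N\sum_{b}c'(b)\leq D\,u(D).
\end{equation}
As $J$ is defined over $\Q$, the number $c'(b)$ does not change when $\bfb$ is replaced by $\sigma_{i}\bfb$.

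We now reduce modulo $\mathfrak{p}$. Let $\F$ be the residue field, and define $\overline{U}_{D}$ like $U_{D}$, with coefficients in $\F$. Let $\overline{J}\subset\overline{U}_{D}$ be spanned by the reductions of the polynomials in $J$ with integer coefficients. These polynomials form a direct summand of the lattice of all integer polynomials in $U_{D}$. Hence $\dim\overline{J}=\dim J$, and $\overline{J}$ has codimension at most $u(D)$. Note also that $\overline{J}$ contains $\overline{U}_{D-p}$. Let $\overline{F}_{i,b}$ be spanned by the reductions of the polynomials $(\bfy-\sigma_{i}\bfb)^{\bfe}$ that define $F_{D}^{D-b}(\sigma_{i}\bfb)$. The rank of a matrix cannot increase on reduction, and therefore
\begin{equation}\label{semi}
c'(b)\leq\dim\overline{U}_{D}/(\overline{J}+\overline{F}_{i,b})\qquad(0\leq i\leq n).
\end{equation}

Consider the graded ring
$$\mathcal{T}=\F[x_{0},\ldots,x_{n}]/(x_{0}^{p},\ldots,x_{n}^{p}).$$
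Since $\F$ has characteristic $p$, the $p$th power of every linear form vanishes in $\mathcal{T}$. Let $\iota\colon\overline{U}_{D}\to\mathcal{T}_{D}$ send $f$ to $x_{0}^{D}f(x_{1}/x_{0},\ldots,x_{n}/x_{0})$. Inspection of the monomials shows that $\iota$ is surjective with kernel $\overline{U}_{D-p}$. This kernel lies in $\overline{J}$, so the quotient in (\ref{semi}) is isomorphic to $\mathcal{T}_{D}/(\iota\overline{J}+\iota\overline{F}_{i,b})$.

The space $\iota\overline{F}_{i,b}$ is spanned by the products
$$x_{0}^{a}\prod_{j=1}^{n}\big(x_{j}-\overline{\sigma_{i}\beta_{j}}\,x_{0}\big)^{e_{j}}\qquad(0\leq a\leq b,\ \ a+\lvert\bfe\rvert=D).$$
We have omitted the condition $e_{j}\leq p-1$, as we may, because a product which violates it is zero in $\mathcal{T}$. The $n$ linear forms in brackets are a basis of those that vanish at the reduction $\overline{\mathbf{v}}_{i}$ of $\mathbf{v}_{i}$, and together with $x_{0}$ they span all linear forms. Consequently $\iota\overline{F}_{i,b}$ contains every product of $D$ linear forms of which at most $b$ fail to vanish at $\overline{\mathbf{v}}_{i}$.

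Since $p$ is good, the vectors $\overline{\mathbf{v}}_{0},\ldots,\overline{\mathbf{v}}_{n}$ form a basis of $\F^{N}$. Let $w_{0},\ldots,w_{n}$ be the dual basis of linear forms. The monomials $w_{0}^{f_{0}}\cdots w_{n}^{f_{n}}$ of degree $D$ span $\mathcal{T}_{D}$. Choose a set $\mathcal{M}$ of exponent vectors $\mathbf{f}$ whose monomials give a basis of $\mathcal{T}_{D}/\iota\overline{J}$. Then $\#\mathcal{M}\leq u(D)$. By the previous paragraph, every monomial with $f_{i}\leq b$ lies in $\iota\overline{F}_{i,b}$, and so (\ref{semi}) gives
$$c'(b)\leq\#\{\mathbf{f}\in\mathcal{M}:\ f_{i}>b\}.$$
On summing over $b$ and over the $N$ values of $i$, we obtain
$$N\sum_{b}c'(b)\leq\sum_{\mathbf{f}\in\mathcal{M}}(f_{0}+\cdots+f_{n})\leq D\,u(D),$$
which is (\ref{goal}).
\end{proof}

We use the proposition to find a degree $D$ at which the elements of $A_{D}$ vanish to a high order on average. The idea is to choose $D$ where $u$ passes from fast to slow growth, and to represent the elements of $A_{D}$ by polynomials of somewhat larger degree.

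\begin{lem}\label{lembasis}
Suppose that $p=6L+1$ with $L$ an integer, and that $1\notin I$. Then there is an integer $D\geq 0$ with the following property. The space $A_{D}\otimes k$ has a basis $g_{1},\ldots,g_{h}$, where $h\geq 1$, such that each $g_{m}$ is represented modulo $I\otimes k$ by a polynomial vanishing to order at least $\nu_{m}$ at $\bfb$, and
\begin{equation}\label{average}
\frac{1}{h}\sum_{m=1}^{h}\nu_{m}\geq\Big(1-\frac{2}{N}\Big)(D+L)-\frac{L}{4}.
\end{equation}
\end{lem}

\begin{proof}
The function $u$ is bounded and $u(0)=1$. Choose $D\geq 0$ to maximise $u(D)2^{-D/L}$, and put $h=u(D)$. Then $u(D+l)\leq 2^{l/L}h$ for every integer $l$, positive or negative. Proposition \ref{propfrob}, applied in degree $D+L$, gives
\begin{align*}
\frac{1}{h}\sum_{\nu=1}^{D+L}c_{D+L}(\nu)&\leq\frac{2(D+L)}{N}+6L\cdot 2^{1-p/L}+\sum_{l>6L}2^{1-l/L}\\
&\leq\frac{2(D+L)}{N}+\frac{L}{32}\Big(6+\frac{1}{\log 2}\Big)\leq\frac{2(D+L)}{N}+\frac{L}{4}.
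\end{align*}

For $0\leq\nu\leq D+L$, let $G^{\nu}$ be the intersection of $A_{D}\otimes k$ with the image of $F_{D+L}^{\nu}(\bfb)$ in $A_{D+L}\otimes k$. These spaces decrease from $G^{0}=A_{D}\otimes k$, and $\dim G^{\nu}\geq h-c_{D+L}(\nu)$. Choose a basis $g_{1},\ldots,g_{h}$ of $G^{0}$ which contains a basis of each $G^{\nu}$, and let $\nu_{m}$ be the largest $\nu$ with $g_{m}\in G^{\nu}$. Then
$$\sum_{m=1}^{h}\nu_{m}=\sum_{\nu=1}^{D+L}\dim G^{\nu}\geq h(D+L)-\sum_{\nu=1}^{D+L}c_{D+L}(\nu),$$
and (\ref{average}) follows.
\end{proof}

\section{An application of the subspace theorem}\label{secsubspace}

We now prove Theorem \ref{thmC}. Put $n=N-1$, and relabel the algebraic numbers as $\alpha_{0},\ldots,\alpha_{n}$. Suppose that (\ref{system}) is soluble along a sequence of values $t\to\infty$, and write $t=H^{N}$. Thus
$$1\leq q_{j}\leq H^{1/8},\qquad \lvert\alpha_{j}t-a_{j}/q_{j}\rvert\leq H^{-3}\qquad(0\leq j\leq n).$$
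After discarding finitely many terms, we have $\lvert a_{0}/q_{0}\rvert\asymp t$. Define
$$\beta_{j}=\frac{\alpha_{j}}{\alpha_{0}},\qquad \xi_{j}=\frac{a_{j}q_{0}}{q_{j}a_{0}}\qquad(1\leq j\leq n).$$
The vector $\bfb$ satisfies the hypothesis of Section \ref{secorders}, and the rational points $\bfx$ satisfy
\begin{equation}\label{close}
\xi_{j}-\beta_{j}\ll H^{-N-3}.
\end{equation}

Fix a good prime $p=6L+1$. Each infinite subsequence determines a subspace of $U$, consisting of the polynomials that vanish at all of its points $\bfx$. We pass to a subsequence for which this subspace, which we call $I$, has the largest possible dimension. Then $1\notin I$, and a polynomial in $U\setminus I$ vanishes at $\bfx$ for only finitely many terms. Every element of $(U/I)\otimes k$ has a well-defined value at each $\bfx$.

Let $D$, $h$, $g_{m}$ and $\nu_{m}$ be as in Lemma \ref{lembasis}. These do not vary along the sequence. Choose monomials $f_{1},\ldots,f_{h}\in U_{D}$ which give a basis of $A_{D}$, and put
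$$W=a_{0}^{D}(q_{1}\cdots q_{n})^{6L},\qquad \bfz=\big(Wf_{1}(\bfx),\ldots,Wf_{h}(\bfx)\big).$$
If $\bfy^{\bfe}\in U_{D}$, then
$$W\bfx^{\bfe}=a_{0}^{D-\lvert\bfe\rvert}q_{0}^{\lvert\bfe\rvert}\prod_{j=1}^{n}a_{j}^{e_{j}}q_{j}^{6L-e_{j}}$$
is an integer. Hence $\bfz\in\Z^{h}$, and clearly $\lvert\bfz\rvert\leq H^{O(1)}$. A non-zero rational linear form in $\bfz$ equals $Wf(\bfx)$ for some $f\in U_{D}\setminus I$, so it vanishes only finitely often. The sequence $(\bfz,H)$ thus satisfies the hypotheses of Lemma \ref{lemseq}.

Since the $g_{m}$ form a basis of $A_{D}\otimes k$, there are linearly independent linear forms $\Lambda_{m}$ with coefficients in $k$ such that $\Lambda_{m}(\bfz)=Wg_{m}(\bfx)$. By (\ref{close}), we have $g_{m}(\bfx)\ll H^{-(N+3)\nu_{m}}$. Moreover
$$W\ll H^{(N+1/8)D+3L(N-1)/4}.$$
In view of (\ref{average}), it follows that $\Lambda_{1}(\bfz)\cdots\Lambda_{h}(\bfz)\ll H^{\gamma}$, where
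\begin{align*}
\frac{\gamma}{h}&=\Big(N+\frac{1}{8}\Big)D+\frac{3L(N-1)}{4}-(N+3)\Big(\Big(1-\frac{2}{N}\Big)(D+L)-\frac{L}{4}\Big)\\
&=\Big(\frac{6}{N}-\frac{7}{8}\Big)D+\Big(\frac{6}{N}-1\Big)L.
\end{align*}
This is negative for $N\geq 7$, which contradicts Lemma \ref{lemseq}. The proof of Theorem \ref{thmC} is complete.\qed

\section{A pointwise estimate and proof of Theorem \ref{thmA}}\label{secpoint}

Theorem \ref{thmC} shows that, for any given $t$, few of the theta series can be close to their maximal size.

\begin{lem}\label{lemfew}
Let $\alpha_{1},\ldots,\alpha_{r}$ be positive algebraic numbers linearly independent over $\Q$, and let $K\geq 1$ be fixed. If $R$ is sufficiently large and $1/R\leq t\leq R^{K}$, then $\rho_{j}(t)\leq R^{1/42}$ for at most $6K$ indices $j\leq r$.
\end{lem}

\begin{proof}
Put $S=R^{1/42}$, and let $\mathcal{J}$ be the set of $j\leq r$ with $\rho_{j}\leq S$. We may suppose that $\mathcal{J}$ is not empty. For $j\in\mathcal{J}$, the definition (\ref{rho}) gives
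\begin{equation}\label{small}
q_{j}\leq S,\qquad \lvert\alpha_{j}t-a_{j}/q_{j}\rvert\leq S^{-83}.
\end{equation}
As $t\geq S^{-42}$, we must have $a_{j}\geq 1$. Hence $t\gg 1/S$, and in particular $t\geq S^{-2}$.

Let $N$ be the least integer with $N\geq 7$ and $S^{8N}\geq t$. If $N>7$, then $S^{8(N-1)}<t\leq S^{42K}$. In either case $N-1\leq 6K$. Put $m=\lceil S^{8N}/t\rceil$. Then $m\leq 2S^{58}$ if $N=7$, and $m\leq 2S^{8}$ otherwise. The number $t'=mt$ lies between $S^{8N}$ and $2S^{8N}$. For $j\in\mathcal{J}$ and large $R$, we therefore deduce from (\ref{small}) that
$$q_{j}\leq(t')^{1/(8N)},\qquad \Big\lvert\alpha_{j}t'-\frac{ma_{j}}{q_{j}}\Big\rvert\leq 2S^{-25}\leq(t')^{-3/N}.$$
We apply Theorem \ref{thmC} to each of the finitely many subsets of $\{\alpha_{1},\ldots,\alpha_{r}\}$ with at least seven elements. Once $R$ is large, it shows that $\mathcal{J}$ has fewer than $N$ elements. Thus $\#\mathcal{J}\leq N-1\leq 6K$.
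\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
If $r\leq 90$, the upper bound follows from the trivial estimate $P_{Q}(R)\ll R^{d-1}$. Otherwise put $K=r/90$, and relabel the coefficients so that the first $r$ are linearly independent. Let $1/R\leq t\leq R^{K}$. By Lemma \ref{lemfew}, at least $r-6K=84K$ of the $\rho_{j}$ exceed $R^{1/42}$, and so Lemma \ref{lemtheta} gives
$$\Theta(t)\ll R^{d}(\rho_{1}\cdots\rho_{d})^{-1/2}\leq R^{d-K}.$$
Since $K\leq d/2$, Lemma \ref{lemred} now yields $P_{Q}(R)\ll R^{d-K}\log R$. This proves the upper bound.

For the lower bound, fix a basis of the additive group generated by the $\alpha_{j}$, which is free of rank $r$. If $Q(\bfm)\leq R^{2}$, then the coordinates of $Q(\bfm)$ in this basis are integers of size $O(R^{2})$. The lattice points with $R^{2}/4<Q(\bfm)\leq R^{2}$ thus give $O(R^{2r})$ distinct values, while there are $\gg R^{d}$ such points. For every large $R$, the function $P_{Q}$ therefore has a jump of size $\gg R^{d-2r}$ in $(R/2,R]$. Hence $\omega(Q)\geq d-2r$.
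\end{proof}

\section{The case of independent monomials}\label{secindep}

Throughout this section we assume the hypothesis of Theorem \ref{thmB}. It implies that the $\alpha_{j}$ themselves are linearly independent over $\Q$. No auxiliary variety can now intervene, and this permits a sharper pointwise estimate. We shall combine it with a bound for the measure of the set on which $\Theta$ is large. We fix $K\geq 1$.

\begin{lem}\label{lemsup}
Fix $z$ with $0<z<1$, and put $\mu=\sum_{e=0}^{\delta}ez^{e}\big/\sum_{e=0}^{\delta}z^{e}$. For $1/R\leq t\leq R^{K}$, define $\kappa$ and $E$ by
$$t=R^{\kappa-2},\qquad \rho_{1}\cdots\rho_{d}=R^{d-E}.$$
Then, uniformly in $t$ as $R\to\infty$,
$$E\leq\Big(1-\frac{2\mu}{\delta}\Big)d+\frac{z\kappa}{\delta(1-z)}+o(1).$$
\end{lem}

\begin{proof}
Both $\kappa$ and $E$ are bounded. It is enough to consider a sequence of pairs $(R,t)$ along which $R\to\infty$, $\kappa\to\kappa_{0}$ and $E\to E_{0}$, and to prove the inequality for the limits.

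If $a_{j}=0$ then $\rho_{j}\gg R^{2}t\geq 1/t$, and otherwise $\rho_{j}\geq q_{j}\gg 1/t$. Hence $\kappa_{0}=1$ implies $E_{0}=0$, and the inequality then holds because $\mu\leq\delta/2$. We may thus suppose that $\kappa_{0}>1$. In this proof we write $\bfx=(a_{1}/q_{1},\ldots,a_{d}/q_{d})$ and $\bfa=(\alpha_{1},\ldots,\alpha_{d})$. Since $Rt\to\infty$, we have $\bfx/t\to\bfa$.

Let $V_{D}$ be the space of homogeneous polynomials of degree $D$ in $d$ variables, with algebraic coefficients and degree at most $\delta$ in each variable. Let $n_{D}$ be its dimension, with $n_{D}=0$ for $D<0$. Fix $D$ with $0\leq D\leq\delta d$, and put $W=(q_{1}\cdots q_{d})^{\delta}$. Let $\bfz$ be the integer vector with coordinates $W\bfx^{\bfe}$, where $\bfy^{\bfe}$ runs over the monomials in $V_{D}$. By hypothesis, a non-zero $f\in V_{D}$ with rational coefficients does not vanish at $\bfa$. It therefore vanishes at $\bfx$ only finitely often, so Lemma \ref{lemseq} applies to the sequence $(\bfz,R)$.

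The operator $\partial=\sum_{j}\alpha_{j}\,\partial/\partial y_{j}$ maps $V_{D}$ into $V_{D-1}$. If $f\in V_{D}$ and $\partial^{m+1}f=0$, then Taylor's formula gives
$$f(\bfx)=\sum_{l=0}^{m}\frac{t^{l}}{l!}(\partial^{l}f)(\bfx-t\bfa).$$
For a monomial $\bfy^{\bfe}\in V_{D-l}$, we find from (\ref{rho}) that
$$W\lvert(\bfx-t\bfa)^{\bfe}\rvert=\prod_{j=1}^{d}q_{j}^{\delta-e_{j}}\lvert q_{j}\alpha_{j}t-a_{j}\rvert^{e_{j}}\leq R^{\delta(d-E)-2(D-l)}.$$
Consequently $Wf(\bfx)\ll R^{\delta(d-E)-2D+\kappa m}$.

The kernel of $\partial^{l}$ has codimension at most $n_{D-l}$ in $V_{D}$. Choose a basis of $V_{D}$ which contains a basis of each of these kernels, and attach to each of its members $f$ the least $m$ with $\partial^{m+1}f=0$. The sum of these integers $m$ is at most $\sum_{l\geq 1}n_{D-l}$. The corresponding numbers $Wf(\bfx)$ are independent linear forms in $\bfz$. Lemma \ref{lemseq} therefore gives
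$$\big(\delta(d-E_{0})-2D\big)n_{D}+\kappa_{0}\sum_{l\geq 1}n_{D-l}\geq 0.$$
We multiply by $z^{D}$ and sum over $0\leq D\leq\delta d$. With $Z=(1+z+\cdots+z^{\delta})^{d}$, one has
$$\sum_{D}n_{D}z^{D}=Z,\qquad \sum_{D}Dn_{D}z^{D}=\mu dZ,\qquad \sum_{D}z^{D}\sum_{l\geq 1}n_{D-l}\leq\frac{zZ}{1-z}.$$
It follows that $\delta(d-E_{0})-2\mu d+z\kappa_{0}/(1-z)\geq 0$, as required.
\end{proof}

The next lemma says that the events $\rho_{j}\leq B_{j}$ behave as if they were independent, provided that not too many of them are imposed.

\begin{lem}\label{lemmeas}
Let $T\geq 1/R$, let $\mathcal{S}\subset\{1,\ldots,d\}$, and let $1\leq B_{j}\leq R$ for $j\in\mathcal{S}$. Suppose that
\begin{equation}\label{budget}
\prod_{j\in\mathcal{S}}\frac{R^{2}}{B_{j}}\leq TR^{2}.
\end{equation}
Then the set of $t\in[T,2T]$ such that $\rho_{j}(t)\leq B_{j}$ for all $j\in\mathcal{S}$ has measure $\ll TR^{\varepsilon}\prod_{j\in\mathcal{S}}(B_{j}/R)^{2}$.
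\end{lem}

\begin{proof}
Put $M_{j}=\lceil R^{2}/(4B_{j})\rceil$ and
$$\Psi_{j}(x)=\sum_{q\leq B_{j}}\Big\lvert\frac{1}{M_{j}}\sum_{m=1}^{M_{j}}e(mqx)\Big\rvert^{2}.$$
If $\rho_{j}\leq B_{j}$, then $q_{j}\leq B_{j}$ and $\lVert q_{j}\alpha_{j}t\rVert\leq 1/(2M_{j})$, so that $\Psi_{j}(\alpha_{j}t)\gg 1$. The function $\Psi_{j}$ is a non-negative trigonometric polynomial of degree at most $R^{2}$. Its constant term is $O(B_{j}^{2}R^{-2})$, and by the divisor bound its other coefficients are $O(B_{j}R^{\varepsilon-2})$.

Fix an integrable function $\psi\geq 0$ with $\psi\geq 1$ on $[1,2]$ whose Fourier transform is supported in $[-1,1]$. The measure in question is
$$\ll\int_{-\infty}^{\infty}\psi(t/T)\prod_{j\in\mathcal{S}}\Psi_{j}(\alpha_{j}t)\,dt.$$
When the product is expanded, only frequencies $\bfh=(h_{j})_{j\in\mathcal{S}}$ with $\lvert h_{j}\rvert\leq R^{2}$ and $\lvert\sum h_{j}\alpha_{j}\rvert\leq 1/T$ survive. The frequency $\bfh=\mathbf{0}$ makes an acceptable contribution.

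Let $\mathcal{S}'$ be a non-empty subset of $\mathcal{S}$. By Theorem \ref{schmidt}(ii), the numbers $\sum_{j\in\mathcal{S}'}h_{j}\alpha_{j}$ with $\lvert h_{j}\rvert\leq R^{2}$ are separated by $\gg R^{2-2\#\mathcal{S}'-\varepsilon}$. One of them is zero, so the number of the others in $[-1/T,1/T]$ is $O(R^{2\#\mathcal{S}'-2+\varepsilon}/T)$. The frequencies whose support is exactly $\mathcal{S}'$ thus contribute
$$\ll TR^{\varepsilon}\prod_{j\in\mathcal{S}}\frac{B_{j}^{2}}{R^{2}}\cdot\frac{1}{TR^{2}}\prod_{j\in\mathcal{S}'}\frac{R^{2}}{B_{j}},$$
and this is acceptable by (\ref{budget}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
The trivial bound $\omega(Q)\leq d-1$ suffices when $d\leq 4$, so let $d\geq 5$. We apply Lemma \ref{lemred} with $K=d/2$. The range of integration splits into $O((\log R)^{d+1})$ non-empty sets, on each of which
$$T\leq t\leq 2T,\qquad B_{j}/2<\rho_{j}\leq B_{j}\qquad(1\leq j\leq d),$$
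with $1/R\leq T\leq R^{d/2}$ and $1\leq B_{j}\leq R$. Consider one of these sets. Write $T=R^{\kappa-2}$ and $B_{j}=R^{1-\eta_{j}}$, relabel so that $1\geq\eta_{1}\geq\cdots\geq\eta_{d}\geq 0$, and let $\eta$ be the mean of the $\eta_{j}$. On this set, Lemma \ref{lemtheta} gives $\Theta(t)\ll R^{d(1+\eta)/2}$.

Let $m\geq 0$ be the largest integer with $\sum_{j\leq m}(1+\eta_{j})\leq\kappa$. Since $\kappa\leq d/2+2<d$, we have $m<d$. The mean of $\eta_{1},\ldots,\eta_{m+1}$ is at least $\eta$, and hence
$$1+\sum_{j\leq m}\eta_{j}\geq\sum_{j\leq m+1}\eta_{j}\geq\frac{\eta}{1+\eta}\sum_{j\leq m+1}(1+\eta_{j})\geq\frac{\eta\kappa}{1+\eta}.$$
The set $\mathcal{S}=\{1,\ldots,m\}$ satisfies (\ref{budget}). By Lemma \ref{lemmeas}, our set therefore contributes $O(R^{d/2+2+\lambda d+\varepsilon})$ to the integral in Lemma \ref{lemred}, where
$$\lambda=\frac{\eta}{2}-\frac{2\eta}{1+\eta}\cdot\frac{\kappa}{d}.$$
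The set is not empty, so Lemma \ref{lemsup} applies at one of its points. The two parameters in that lemma differ from the present $\kappa$ and from $\eta d$ by $o(1)$.

If $\delta=1$, we take $z=3/5$, so that $\mu=3/8$. Lemma \ref{lemsup} gives $\eta d\leq d/4+3\kappa/2+o(1)$, that is, $\kappa/d\geq(4\eta-1)/6-o(1)$. Therefore
$$\lambda\leq\frac{5\eta(1-\eta)}{6(1+\eta)}+o(1)\leq\frac{5}{6}\big(3-2\sqrt{2}\big)+o(1).$$
The last constant is smaller than $0.143$, and the first assertion follows.

If $\delta=7$, we take $z=9/10$. Then $\mu=9-8z^{8}/(1-z^{8})>2.95$, so that $1-2\mu/7<0.16$. Lemma \ref{lemsup} gives $\kappa/d\geq 7(\eta-0.16)/9-o(1)$, and therefore
$$\lambda\leq\frac{1}{10}-\frac{95\eta^{2}-58.4\eta+9}{90(1+\eta)}+o(1).$$
The quadratic in the numerator is always positive, since $58.4^{2}<4\cdot 95\cdot 9$. Hence $\lambda\leq 1/10+o(1)$, which proves the second assertion.
\end{proof}

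\begin{thebibliography}{99}

\bibitem{BG} V. Bentkus and F. G\"otze, \emph{Lattice point problems and distribution of values of quadratic forms}, Ann. of Math. (2) \textbf{150} (1999), 977--1027.

\bibitem{Bes} A. S. Besicovitch, \emph{On the linear independence of fractional powers of integers}, J. London Math. Soc. \textbf{15} (1940), 3--6.

\bibitem{BGHM} P. Buterus, F. G\"otze, T. Hille and G. Margulis, \emph{Distribution of values of quadratic forms at integral points}, Invent. Math. \textbf{227} (2022), 857--961.

\bibitem{CZ} P. Corvaja and U. Zannier, \emph{On a general Thue's equation}, Amer. J. Math. \textbf{126} (2004), 1033--1055.

\bibitem{Div} B. Divi\v{s}, \emph{\"Uber Gitterpunkte in mehrdimensionalen Ellipsoiden}, Czechoslovak Math. J. \textbf{20} (1970), 130--139.

\bibitem{EF} J.-H. Evertse and R. G. Ferretti, \emph{Diophantine inequalities on projective varieties}, Int. Math. Res. Not. (2002), no. 25, 1295--1330.

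\bibitem{FW} G. Faltings and G. W\"ustholz, \emph{Diophantine approximations on projective spaces}, Invent. Math. \textbf{116} (1994), 109--138.

\bibitem{Got} F. G\"otze, \emph{Lattice point problems and values of quadratic forms}, Invent. Math. \textbf{157} (2004), 195--226.

\bibitem{IKKN} A. Ivi\'c, E. Kr\"atzel, M. K\"uhleitner and W. G. Nowak, \emph{Lattice points in large regions and related arithmetic functions: recent developments in a very classic topic}, arXiv:math/0410522.

\bibitem{Jar} V. Jarn\'ik, \emph{\"Uber Gitterpunkte in mehrdimensionalen Ellipsoiden}, Math. Ann. \textbf{100} (1928), 699--721.

\bibitem{MR} D. McKinnon and M. Roth, \emph{Seshadri constants, diophantine approximation, and Roth's theorem for arbitrary varieties}, Invent. Math. \textbf{200} (2015), 513--583.

\bibitem{Sch} W. M. Schmidt, \emph{Diophantine approximation}, Lecture Notes in Mathematics \textbf{785}, Springer, Berlin, 1980.

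\bibitem{Sun} X. Sun, \emph{Direct images of bundles under Frobenius morphism}, Invent. Math. \textbf{173} (2008), 427--447.

\end{thebibliography}

\end{document}
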